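\documentclass{amsart}
\usepackage[margin=1.5in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mbb}[1]{\mathbb{#1}}
\newcommand{\mr}[1]{\mathrm{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\qpbar}{\overline{\mathbb{Q}}_p}
\newcommand{\zpbar}{\overline{\mathbb{Z}}_p}
\newcommand{\fpbar}{\overline{\mathbb{F}}_p}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\pD}{{}^{\mathfrak{p}}D}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Mod}{Mod}

\numberwithin{equation}{subsubsection}
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{proposition}[subsubsection]{Proposition}
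\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[subsubsection]{Remark}

\title[Cohomology growth in perfectoid towers]{The growth of mod $\ell$ cohomology in perfectoid towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, in any perfectoid tower of finite \'etale covers of a smooth projective $p$-adic variety, cohomology with coefficients of characteristic $\ell\neq p$ grows sublinearly outside the middle degree. The bound is uniform in $\ell$, in the local system, and in all further covers, and it has a version for open varieties. For a projective manifold carrying an abelian scheme with finite period map, we deduce the asymptotic number of generators of every integral homology group of its deep covers. The proof uses approximate $p$-power roots to make a hypersurface of bounded degree specialize to arbitrarily many hyperplanes.
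\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
Let $p$ be a prime and consider a tower of finite \'etale covers of a smooth $p$-adic variety, such as the tower of level structures on a Shimura variety or a Rapoport--Zink space. One would like to control the cohomology of these covers, with coefficients of characteristic $\ell\neq p$, through the geometry of the diamond at infinite level. For basic EL Rapoport--Zink spaces, Ivanov and Weinstein \cite{IW} proved that a component of this diamond becomes cohomologically smooth once the points with extra endomorphisms are deleted. Howe \cite{Howe} treated the non-basic EL spaces, and conjectured a similar statement for all moduli of local shtukas with one leg. Smoothness forces quasi-compact opens to have finite dimensional cohomology at infinite level.

These results give no information near the deleted points, which Howe calls very special. On a projective variety with non-zero Euler characteristic no such finiteness is possible at all, since the Euler characteristic of a cover is proportional to its degree. One can still hope that this is the only source of linear growth, so that almost all of the cohomology lies in the middle degree. This is the homology growth form of the Singer conjecture (see \cite{Lueck13}, and \cite{BV,CE} for the arithmetic context). With finite coefficients it is false for general aspherical manifolds \cite{AOS}.

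In this work we prove it, for all $\ell\neq p$ at once, whenever the tower is perfectoid. No points are deleted, and we use neither Hecke operators nor a group acting on the tower.

\subsection{A theorem and its consequences}

\subsubsection{}\label{sss.perfectoid}
Let $S^\circ/\qpbar$ be a smooth connected quasi-projective variety, and let
\[ S^\circ=S_0^\circ\leftarrow S_1^\circ\leftarrow S_2^\circ\leftarrow\cdots \]
be a tower of surjective finite \'etale maps. Given a normal projective compactification $S$ of $S^\circ$, we write $S_n$ for the normalization of $S$ in $S_n^\circ$. We call the tower \emph{perfectoid} if, for some $S$ and some $n_0$, the adic space of $S_{n_0}$ over $\mbb{C}_p$ is covered by affinoid opens $U$ such that the completion of $\varinjlim_n\mc{O}(U_n)$ for the supremum norm is a perfectoid algebra. Here $U_n$ is the preimage of $U$ in $S_n$.

\begin{theorem}\label{theorem.main}
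Suppose the tower is perfectoid. Let $X/\qpbar$ be a smooth connected quasi-projective variety of dimension $d$ with a quasi-finite map $X\rightarrow S^\circ$. For every $\epsilon>0$ there is an $n$ with the following property. Let $Y\rightarrow X$ be any connected finite \'etale cover such that $Y\rightarrow S^\circ$ lifts to $S_n^\circ$, and let $\LL$ be any local system on $Y$ over any finite field of characteristic different from $p$. Then
\begin{equation}\label{eq.main}
\dim H^i(Y,\LL)\leq\epsilon\cdot[Y:X]\cdot\rk\LL\qquad\textrm{for all } i<d.
\end{equation}
If $X$ is projective, the same bound holds for all $i>d$.
\end{theorem}

Here $[Y:X]$ is the degree. Some hypothesis on $X\rightarrow S^\circ$ is necessary: if $d\geq 3$, blowing up a point of $X$ adds $[Y:X]$ to the second Betti number of $Y$.

\subsubsection{}\label{sss.abelian}
The Siegel tower is perfectoid by a theorem of Scholze, so we obtain statements in topology. Let $X$ be a smooth connected complex quasi-projective variety of dimension $d$, and let $A/X$ be a principally polarized abelian scheme whose classifying map has finite fibers. Up to finite covers, the examples include Shimura varieties of abelian type (so all arithmetic ball quotients) and the moduli spaces of curves. The class is stable under passing to smooth subvarieties and to smooth ramified covers. We say a connected finite \'etale cover $Y\rightarrow X$ \emph{has level $N$} if $A[N]$ is constant on $Y$. It need not be Galois or defined by congruences. A sequence of such covers is \emph{deep at $p$} if, for each $n$, almost all of its terms have level $p^n$.

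\begin{corollary}\label{cor.level}
For every prime $p$ and every $\epsilon>0$ there is an $n$ such that \eqref{eq.main} holds for all $Y$ of level $p^n$ and all local systems $\LL$ over finite fields of characteristic different from $p$.
\end{corollary}

\begin{corollary}\label{cor.singer}
Suppose $X$ is projective, and set $\beta_d=(-1)^d\chi(X)$ and $\beta_i=0$ for $i\neq d$.
\begin{enumerate}
\item If $(Y_m)$ is deep at one prime $p$, then for every field $F$ of characteristic different from $p$, and uniformly in $F$,
\[ \lim_{m\rightarrow\infty}\frac{\dim H_i(Y_m,F)}{[Y_m:X]}=\beta_i. \]
\item If $(Y_m)$ is deep at two primes, then
\[ \lim_{m\rightarrow\infty}\frac{\textup{minimal number of generators of }H_i(Y_m,\mbb{Z})}{[Y_m:X]}=\beta_i, \]
and the torsion subgroup of $H_*(Y_m,\mbb{Z})$ has $o([Y_m:X])$ generators. If $d\geq 2$, so does the maximal prosolvable quotient of $\pi_1(Y_m)$.
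\end{enumerate}
\end{corollary}

\begin{corollary}\label{cor.mcg}
Let $\Mod_g$ be the mapping class group in genus $g\geq 2$. For every prime $p$ and every $\epsilon>0$ there is an $n$ such that
\[ \dim H^i(\Gamma,M)\leq\epsilon\cdot[\Mod_g:\Gamma]\cdot\dim M\qquad\textrm{for all } i<3g-3, \]
for all finite index subgroups $\Gamma$ of the level $p^n$ subgroup and all finite dimensional representations $M$ of $\Gamma$ over finite fields of characteristic different from $p$.
\end{corollary}

\begin{remark}
With rational coefficients, statements of this kind follow for exhaustive Galois towers from L\"uck's approximation theorem \cite{Lueck94} and $L^2$-vanishing theorems such as Gromov's \cite{Gromov}. With mod $p$ coefficients in a $p$-adic Lie tower, they follow from the vanishing of completed cohomology and the structure of modules over the Iwasawa algebra \cite{CE,BLLS}. Vanishing theorems of this type were proved by Scholze \cite{ScholzeTorsion} for Shimura varieties of Hodge type and by Reinecke \cite{Reinecke} for moduli of curves; see also Bhatt's recent work \cite{BhattTowers} on infinitely ramified towers. That method ties the characteristic of the coefficients to the tower. A finite cover is deep at only finitely many primes, so it cannot bound the number of generators of integral homology.

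For $\ell\neq p$ there is no Noetherian Iwasawa algebra, and the cohomology need not vanish in the limit. The theorem of Caraiani--Scholze \cite{CS} gives concentration in the middle degree after localizing at a generic Hecke eigensystem, but does not bound what remains. The closest results we know on growth are those of Ab\'ert--Bergeron--Fr\k{a}czyk--Gaboriau \cite{ABFG}, for non-uniform lattices in degrees below the $\mbb{Q}$-rank and for $\Mod_g$ in degrees up to about $2g$, and those of \cite{Fraczyk,FMW}, for higher rank lattices in degree one. They allow more general sequences of covers than we do.
\end{remark}

\begin{remark}
We give no rate for $n$ in terms of $\epsilon$. We bound the number of generators of the torsion but not its order, which is the subject of the conjecture in \cite{BV}. We also do not address the smoothness conjecture of \cite{Howe}.
\end{remark}

\subsection{Approximate roots and proof strategy}
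Suppose $X$ is projective. By weak Lefschetz, the cohomology of $Y$ below the middle degree injects into that of an ample divisor. The theorem would therefore be easy if, on deep covers, the polarization became a large multiple of a very ample class. This happens for abelian varieties, but one cannot expect it in general. For example, by Deligne \cite{DeligneCentral}, the Hodge line bundle has no roots of order greater than two on any finite cover of a Siegel variety of genus at least two.

In a perfectoid tower, such roots do exist modulo the maximal ideal of $\zpbar$. Given a power $q$ of $p$, we use them to construct a degeneration of $Y$ in which hypersurfaces of \emph{bounded} degree specialize to hypersurfaces of degree $q$. On the generic fiber, a cell count bounds the Betti numbers of these hypersurfaces by a constant times $[Y:X]\rk\LL$. On the special fiber they can be broken into $q$ parallel hyperplanes, each of which sees the cohomology of $Y$ below the middle degree. Comparing the two gains a factor of $q$. The sheaf theory needed for this comparison is in \S\ref{s.analysis}, where the main result is Proposition~\ref{prop.amplify}.

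The degeneration is constructed in \S\ref{s.perfectoid}. The difficulty there is that the perfectoid hypothesis provides roots only on affinoids, while we need global sections at finite level whose degree does not grow with $q$. We take exact roots on the absolute integral closure and project them down to finite level, using Bhatt's Cohen--Macaulayness theorem \cite{BhattCM} to supply enough projections (Proposition~\ref{prop.sections}). The corollaries are deduced in \S\ref{s.siegel}.

\begin{remark}
Nearby cycles and Artin vanishing are also the basic tools in \cite{CS} and \cite{BhattTowers}. Lemmas~\ref{lemma.lefschetz} and~\ref{lemma.semicontinuity} are forms of results of Deligne and Katz \cite{Katz93,Katz03}, and measuring a sheaf by its general linear sections is in the spirit of \cite{Sawin}. The idea of obtaining uniform global generation by taking traces from the absolute integral closure comes from the theory of test ideals; see Hacon--Lamarche--Schwede \cite{HLS}.
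\end{remark}

\section{Analysis of general sections}\label{s.analysis}
In this section we bound the cohomology of a perverse sheaf above the middle degree in terms of its restrictions to hypersurfaces of large degree. We then compare such restrictions on the two fibers of a scheme over $\zpbar$.

\subsection{Setup}
Fix a finite field $\Lambda$ of characteristic $\ell\neq p$. The ground field is $\qpbar$ or $\fpbar$, and all complexes are bounded constructible complexes of $\Lambda$-modules. We write $(\pD^{\leq0},\pD^{\geq0})$ for the middle perverse $t$-structure, and $h^i$, $h^i_c$ for the dimensions of $H^i$, $H^i_c$. We omit Tate twists, and we omit restriction from the notation. A statement holds for a \emph{general} member of a family if it holds on a dense Zariski open subset of the parameter space.

We use Artin vanishing in the form of \cite[\S4.1]{BBD}: for an affine morphism $f$, the functor $Rf_*$ preserves $\pD^{\leq0}$ and $Rf_!$ preserves $\pD^{\geq0}$. If $f$ is also quasi-finite, both preserve perverse sheaves.

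\subsection{Two inequalities}

\begin{lemma}\label{lemma.lefschetz}
Let $V$ be locally closed in a projective space $\PP$, let $\Q\in\pD^{\leq0}(V)$, and let $m\geq0$. If $L$ is the intersection of $m$ general hyperplanes, then
\[ h_c^m(V,\Q)\leq h_c^{-m}(V\cap L,\Q). \]
\end{lemma}
\begin{proof}
We may assume $m\geq1$ and, extending by zero, that $V=\PP$. Let $i:H\hookrightarrow\PP$ be a general hyperplane. It lowers the dimension of the support of each cohomology sheaf of $\Q$, so $i^*\Q[-1]\in\pD^{\leq0}(H)$. Moreover $i^!\Q\cong i^*\Q[-2]$. Indeed, this holds for the universal hyperplane in $\PP\times\PP^\vee$ and the pullback of $\Q$, since both spaces are smooth over $\PP$, and it passes to a general fiber by generic base change \cite[Th\'eor\`eme 1.9]{DeligneFinitude}. As $\PP\setminus H$ is affine, $H^m(\PP\setminus H,\Q)=0$. Thus the Gysin map
\[ H^{m-1}(H,i^*\Q[-1])\rightarrow H^m(\PP,\Q) \]
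is surjective, and we conclude by induction on $m$.
\end{proof}

\begin{lemma}\label{lemma.semicontinuity}
Let $V$ be an affine variety and let $\Q\in\pD^{\geq0}(V)$. For $1\leq i\leq m$, let $W_i$ be a finite dimensional space of sections generating a line bundle on $V$. For $w\in W:=\prod W_i$, write $V_w$ for the common zero locus. Then the function $w\mapsto h_c^{-m}(V_w,\Q)$ attains its maximum at a general $w$.
\end{lemma}
\begin{proof}
Let $N=\dim W$. The universal zero locus $I\subseteq V\times W$ is a vector bundle of rank $N-m$ over $V$, and $f:I\rightarrow W$ is affine. Hence $\mc{R}:=Rf_!\Q[N-m]$ lies in $\pD^{\geq0}(W)$. The stalk of $\mc{H}:=\mc{H}^{-N}\mc{R}$ at $w$ is $H_c^{-m}(V_w,\Q)$.

Let $j$ be the inclusion of a dense open on which $\mc{H}$ is lisse, and let $i$ be the inclusion of its complement. In the ordinary $t$-structure, $\mc{R}$ is in degrees $\geq-N$ and $i^!\mc{R}$ is in degrees $>-N$. Therefore $\mc{H}\rightarrow j_*j^*\mc{H}$ is injective. Since $W$ is normal, the stalks of $j_*j^*\mc{H}$ have dimension at most the rank of $j^*\mc{H}$.
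\end{proof}

\subsection{Hypersurfaces of large degree}
The second factor in the following statement is needed because the roots constructed in \S\ref{s.perfectoid} come multiplied by an auxiliary linear system. It is important that the bound does not depend on $M$.

\begin{proposition}\label{prop.amplify}
Let $\Q$ be a perverse sheaf on $T=\PP^D\times\PP^M$ with support of dimension at most $d$, and assume $R\pr_{1*}\Q\in\pD^{\leq0}(\PP^D)$. Let $q\geq1$. Suppose that
\[ h^{-m}(Z,\Q)\leq\gamma \]
whenever $Z$ is the intersection of $m\geq1$ general hypersurfaces, each of bidegree $(1,0)$, $(0,1)$, or $(q,1)$. Then, for every $j\geq1$,
\[ h^j(T,\Q)\leq4d^2\gamma\,q^{-j}. \]
\end{proposition}
\begin{proof}
Choose general hypersurfaces $H_1,H_2,\ldots$ of bidegree $(1,0)$ and $H'_1,H'_2,\ldots$ of bidegree $(0,1)$; only finitely many will be used. Lemma~\ref{lemma.lefschetz}, applied to $R\pr_{1*}\Q$, gives
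\[ h^j(T,\Q)\leq h^{-j}(H_1\cap\cdots\cap H_j,\Q). \]
The variety $H_1\cap\cdots\cap H_j$ is stratified by the cells
\[ O_{a,b}=(H_1\cap\cdots\cap H_a\cap H'_1\cap\cdots\cap H'_b)\setminus(H_{a+1}\cup H'_{b+1}),\qquad a\geq j,\ b\geq0. \]
Those with $a+b>d$ miss the support of $\Q$, which leaves at most $d^2$ cells. It thus suffices to show $h_c^{-j}(O,\Q)\leq4\gamma q^{-j}$ for each $O=O_{a,b}$.

Put $H=H_{a+1}$, $H'=H'_{b+1}$, and $V=T\setminus(H\cup H')\cong\mbb{A}^D\times\mbb{A}^M$. The cell $O$ is cut out in $V$ by $a+b$ affine linear functions, the first $j$ of which depend only on the factor $\mbb{A}^D$. Since the hypersurfaces are general, $\Q|_O[-a-b]\in\pD^{\leq0}(O)$. We apply Lemma~\ref{lemma.lefschetz} to this complex in degree $a+b-j\geq0$. This adds $a+b-j$ further affine linear equations and gives
\begin{equation}\label{eq.cell}
h_c^{-j}(O,\Q)\leq h_c^{-m}(\{l_1=\cdots=l_m=0\},\Q),\qquad m=2(a+b)-j,
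\end{equation}
where $l_1,\ldots,l_m$ are affine linear on $V$ and $l_1,\ldots,l_j$ depend only on $\mbb{A}^D$.

For $t\in\mbb{A}^m$, let $L_t=\{l_1=t_1,\ldots,l_m=t_m\}\subseteq V$. By Lemma~\ref{lemma.semicontinuity} for the spaces $\langle1,l_i\rangle$, we have $h_c^{-m}(L_t,\Q)\geq h_c^{-m}(L_0,\Q)$ for $t$ in a dense open subset of $\mbb{A}^m$. This open subset contains a grid
\[ \Sigma=\Sigma_1\times\cdots\times\Sigma_j\times\{t_{j+1}\}\times\cdots\times\{t_m\},\qquad\#\Sigma_i=q. \]
The $q^j$ spaces $L_t$, $t\in\Sigma$, are disjoint. Their union is the zero locus of the $m$ functions
\[ \prod_{t\in\Sigma_i}(l_i-t)\quad(i\leq j),\qquad l_i-t_i\quad(i>j), \]
all of which are restrictions to $V$ of sections of $\mc{O}(q,1)$. A second application of Lemma~\ref{lemma.semicontinuity} now gives
\begin{equation}\label{eq.grid}
q^j\,h_c^{-m}(L_0,\Q)\leq h_c^{-m}(Z\cap V,\Q),
\end{equation}
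for $Z$ the intersection of $m$ general hypersurfaces of bidegree $(q,1)$. By excision and Mayer--Vietoris, the right side is at most
\[ h^{-m}(Z,\Q)+h^{-m-1}(Z\cap H,\Q)+h^{-m-1}(Z\cap H',\Q)+h^{-m-2}(Z\cap H\cap H',\Q), \]
and each term is at most $\gamma$. Combining this with \eqref{eq.cell} and \eqref{eq.grid} finishes the proof.
\end{proof}

\subsection{Comparison with the generic fiber}
For a separated finitely presented scheme $\mf{T}/\zpbar$, write $j:\mf{T}_\eta\hookrightarrow\mf{T}$ and $i:\mf{T}_s\hookrightarrow\mf{T}$ for the generic and special fibers. The nearby cycles functor $\Psi=i^*Rj_*$ commutes with proper pushforward and smooth pullback. It preserves constructibility and perversity \cite[Theorems 1.7 and 1.9]{HS}.

\begin{lemma}\label{lemma.specialize}
Let $\mf{T}$ be a product of projective spaces over $\zpbar$, and let $\G$ be a complex on $\mf{T}_\eta$. Fix a list of $m$ factors of $\mf{T}$, with repetitions allowed. Let $Z_\eta\subseteq\mf{T}_\eta$ and $Z_s\subseteq\mf{T}_s$ each be cut out by $m$ general linear forms on these factors. Then, for all $i$,
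\[ h^i(Z_s,\Psi\G)\leq h^i(Z_\eta,\G). \]
\end{lemma}
\begin{proof}
Let $\mf{W}/\zpbar$ be the affine space of $m$-tuples of linear forms, and let $\mf{I}\subseteq\mf{T}\times\mf{W}$ be the universal zero locus. It is a vector bundle over $\mf{T}$ and is proper over $\mf{W}$. Let $\mc{R}$ be the complex on $\mf{W}_\eta$ obtained from $\G$ by pullback and pushforward. Then $\Psi\mc{R}$ is obtained in the same way from $\Psi\G$, so we must compare the geometric generic stalks of $\Psi\mc{R}$ and $\mc{R}$.

The local ring of $\mf{W}$ at the generic point of $\mf{W}_s$ is the valuation ring of the Gauss norm. Let $F$ be the fraction field of its strict henselization. The generic stalk of $\Psi\mc{R}$ is $R\Gamma(\mr{Gal}(\overline{F}/F),\mc{R}_{\overline{F}})$. The henselian field $F$ has divisible value group and separably closed residue field of characteristic $p$, so its Galois group is pro-$p$. Since $\ell\neq p$, the $i$th cohomology group of this stalk is the subspace of Galois invariants in $H^i(\mc{R}_{\overline{F}})$.
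\end{proof}

\section{The perfectoid case}\label{s.perfectoid}
In this section we prove Theorem~\ref{theorem.main}. The precise estimate is Proposition~\ref{prop.estimate}.

\subsection{Setup}
Fix a perfectoid tower as in \ref{sss.perfectoid}. We may assume $n_0=0$: otherwise we replace $X$ by each of the finitely many components of $X\times_{S^\circ}S^\circ_{n_0}$, and $S$ by the corresponding component of $S_{n_0}$. We may also assume $d\geq1$, and we put $D=\dim S$.

The condition on $U$ in \ref{sss.perfectoid} passes to rational subsets. Indeed, a rational localization of a perfectoid algebra is perfectoid \cite[Theorem 6.3]{ScholzePerfectoid}, hence uniform, so by its universal property it is the completed colimit for that subset. Frobenius is surjective on the unit ball of a perfectoid algebra modulo $p$. Thus, for a power $q$ of $p$ and a function $h\in\mc{O}(U)$ with $|h|\leq1$,
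\begin{equation}\label{eq.root}\tag{$*$}
\textrm{for all } n\gg0 \textrm{ there is a } u\in\mc{O}(U_n)\textrm{ with }|u^q-h|\leq|p|.
\end{equation}
This is the only consequence of the hypothesis that we will use.

Given a finite map $z=[z_0:\cdots:z_D]:S\rightarrow\PP^D$, we write $\mc{O}(1)$ for the pullback of the hyperplane bundle to any scheme over $S$. A \emph{normalized point} of $S_n$ is a $\qpbar$-point $y$ with a trivialization of $y^*\mc{O}(1)$ for which $\max_i|z_i(y)|=1$. Sections of $\mc{O}(m)$ take values in $\qpbar$ at such a point. For $\alpha\in\mbb{Z}_{\geq0}^{D+1}$ we write $z^\alpha=\prod z_i^{\alpha_i}$ and $|\alpha|=\sum\alpha_i$.

\begin{lemma}\label{lemma.local-roots}
Let $x\in S^\circ(\qpbar)$. There are a finite map $z:S\rightarrow\PP^D$, a form $\Delta\in\zpbar[z_0,\ldots,z_D]$ of degree $e\geq1$, and a finite set $\mc{F}$ of sections of positive powers of $\mc{O}(1)$ on $S$, such that:
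\begin{enumerate}
\item $\Delta(x)\neq0$, and every $S_n\rightarrow\PP^D$ is \'etale over $\{\Delta\neq0\}$.
\item Each $f\in\mc{F}$ is integral over $\zpbar[z_0,\ldots,z_D]$, and at each normalized point some $f\in\mc{F}$ has absolute value $1$.
\item For every power $q$ of $p$ there is an $n$ with the following property. For all $f\in\mc{F}$ and $|\alpha|=q$, there is a section $u_{f,\alpha}$ of $\mc{O}(1)$ on $\{f\neq0\}\subseteq S_n$ satisfying $|u_{f,\alpha}^q-z^\alpha|\leq|p|$ at every normalized point where $|f|=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a very ample line bundle $\mc{L}$ on $S$. Passing to rational subsets, choose a finite cover by affinoids $U$ as in \ref{sss.perfectoid} on which $\mc{L}$ is trivial. Start with the closure of $S$ in a projective space over $\zpbar$ under an embedding given by $\mc{L}$. After an admissible blow-up, the cover is induced by a Zariski open cover of the special fiber \cite[Lemma 4.4]{BL}. The ideal that is blown up contains a power of $p$, so it is defined over $\zpbar$. We obtain a flat projective model $\mf{S}\subseteq\PP^N_{\zpbar}$ of $S$ on which the cover is Zariski, and whose hyperplane bundle restricts to a power of $\mc{L}$.

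Consider tuples $(z_0,\ldots,z_D)$ of linear forms on $\PP^N$. Those that are integral and have no common zero on $\mf{S}$ form a non-empty $p$-adically open set, which is therefore Zariski dense. For a general tuple, the fiber of $z$ through $x$ is the intersection of $S$ with $D$ general hyperplanes through $x$. By Bertini's theorem it is reduced and contained in $S^\circ$. Choose $z$ with both properties. Then $z$ is finite on $\mf{S}$, and over a neighborhood of $z(x)$ it is \'etale with fibers in $S^\circ$. Any $\Delta$ of positive degree that vanishes outside this neighborhood but not at $z(x)$ satisfies (1).

Let $\mc{F}$ be a finite set of forms of positive degree on $\PP^N_{\zpbar}$ whose non-vanishing loci cover $\mf{S}_s$, chosen so that each of these loci lies in a member of the Zariski cover and in some $\{z_i\neq0\}$. Then (2) holds. For $f\in\mc{F}$, the affinoid $\{|f|=1\}$ lies in a set $U\cap\{|z_i|=1\}$. This set is rational in $U$, because $\mc{O}(1)$ is trivial on $U$. Apply \eqref{eq.root} on it to $h=z^\alpha/z_i^q$, and restrict the root to $\{|f|=1\}$. Regular functions on the affine variety $\{f\neq0\}\subseteq S_n$ are dense in the functions on this affinoid, so we may take the root to be regular and defined over $\qpbar$. Multiplying it by $z_i$ gives $u_{f,\alpha}$.
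\end{proof}

\subsection{Construction of global roots}
Fix $z$, $\Delta$, $e$, and $\mc{F}$ as in Lemma~\ref{lemma.local-roots}. We now replace the local roots by global sections whose degree is independent of $q$ and $n$.

\begin{proposition}\label{prop.sections}
Let $q$ and $n$ be as in Lemma~\ref{lemma.local-roots}-(3), and let $S'$ be a connected component of $S_n$. There are finitely many sections
\[ \sigma_a\in H^0(S',\mc{O}(e)),\qquad\sigma_{a,\alpha}\in H^0(S',\mc{O}(e+1))\qquad(0\leq a\leq M,\ |\alpha|=q) \]
such that, for every normalized point $y$ of $S'$ with $\Delta(y)\neq0$ and every $w\in\qpbar$ with $w^q=z^\alpha(y)$,
\begin{equation}\label{eq.sections}
|\sigma_{a,\alpha}(y)-w\,\sigma_a(y)|<\max_b|\sigma_b(y)|.
\end{equation}
\end{proposition}

\subsubsection{}\label{sss.bhatt}
We first state the result of Bhatt that we need. Let $E/\mbb{Q}_p$ be finite with uniformizer $\varpi$, and let $P=\mc{O}_E[z_0,\ldots,z_D]$. Let $\PP^+$ be the normalization of $\PP^D_{\mc{O}_E}$ in an algebraic closure of its function field, and let
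\[ B=\bigoplus_{m\geq0}H^0(\PP^+,\mc{O}(m)) \]
be the graded absolute integral closure of $P$. By \cite[Theorem 6.1]{BhattCM}, $B/p$ is Cohen--Macaulay:
\[ H^i_{(z_0,\ldots,z_D)}(B/p)=0\qquad\textrm{for } i\leq D. \]
Since $B/p$ is filtered by copies of $B/\varpi$, the lowest non-zero local cohomology group of $B/\varpi$ injects into that of $B/p$, so the same vanishing holds for $B/\varpi$. The higher Koszul homology of the $z_i$ on $B/\varpi$ therefore vanishes, and $B/\varpi$ is a free graded $P/\varpi$-module by the graded Nakayama lemma.

Lift a homogeneous basis to elements $b_\nu\in B$. As $B$ has no $\varpi$-torsion, they form a basis modulo every power of $\varpi$. The graded pieces of $P$ are complete, so the coordinates define $P$-linear maps $\lambda_\nu:B\rightarrow P$, homogeneous of degree $-\deg b_\nu\leq0$, with
\begin{equation}\label{eq.expansion}
b=\sum_\nu\lambda_\nu(b)\,b_\nu\qquad(b\in B).
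\end{equation}
This means that, modulo any power of $\varpi$, the sum is finite and the equality holds.

\begin{proof}[Proof of Proposition~\ref{prop.sections}]
Choose $E$ containing $p^{1/q}$ and such that $S'$, $z$, $\Delta$, the $f\in\mc{F}$, and the $u_{f,\alpha}$ are defined over $E$. Let $R$ be the integral closure of $P$ in the section ring of $(S'_E,\mc{O}(1))$. It is a normal graded domain, finite over $P$, and $R[1/p]$ is that section ring. An embedding of function fields gives $R\subseteq B$. The normalized points of $S'$ are the $\mc{O}_E$-algebra maps $R\rightarrow\zpbar$ sending some $z_i$ to a unit.

\emph{Step 1: the projections.} The trace identifies $\mr{Hom}_P(R,P)$ with the inverse different $R^\vee\subseteq\mr{Frac}\,R$, a finitely generated graded $P$-module. We have
\begin{equation}\label{eq.tame}
\Delta R^\vee\subseteq R[1/p].
\end{equation}
Indeed, this can be checked at the height one primes of $R[1/p]$. If such a prime has ramification index $r>1$, then $R^\vee$ has valuation $1-r$ there because the residue characteristic is zero, while $\Delta$ has valuation at least $r$.

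Define homogeneous $R$-linear maps $\rho_\nu:B\rightarrow R^\vee$ by
\[ \Tr(\rho_\nu(b)\,r)=\lambda_\nu(br)\qquad(r\in R), \]
and let $\tau\subseteq R^\vee$ be the graded $P$-submodule generated by the elements $\rho_\nu(1)$. Expanding $r$ by \eqref{eq.expansion} gives $\lambda_\nu(br)=\sum_\mu\lambda_\nu(bb_\mu)\lambda_\mu(r)$, that is,
\[ \rho_\nu(b)=\sum_\mu\lambda_\nu(bb_\mu)\,\rho_\mu(1). \]
For homogeneous $b$ this sum converges in one graded piece of $R^\vee$, since $R$ is finite over $P$. That piece is a finite $\mc{O}_E$-module, so its submodules are closed. It follows that $\rho_\nu(B)\subseteq\tau$ for every $\nu$.

Choose finitely many $\nu$ for which the $\rho_\nu(1)$ generate $\tau$. Let $\theta_0,\ldots,\theta_M$ be the maps $\Delta z_i^{\deg b_\nu}\rho_\nu$, for these $\nu$ and for $0\leq i\leq D$. They are $R$-linear maps $B\rightarrow\Delta\tau$ of degree $e$. Choose $w_\alpha\in B$ of degree one with $w_\alpha^q=z^\alpha$, and set
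\[ \sigma_a=\theta_a(1),\qquad\sigma_{a,\alpha}=\theta_a(w_\alpha). \]
By \eqref{eq.tame}, these are sections of $\mc{O}(e)$ and $\mc{O}(e+1)$ on $S'$. For a normalized point $y$, put $\|\sigma(y)\|=\max_a|\sigma_a(y)|$. Some $z_i(y)$ is a unit, so
\begin{equation}\label{eq.dominate}
|h(y)|\leq\|\sigma(y)\|\qquad\textrm{for all } h\in\Delta\tau.
\end{equation}

\emph{Step 2: if $\Delta(y)\neq0$, then $\|\sigma(y)\|\neq0$.} Let $y=y_1,\ldots,y_k$ be the normalized points that agree with $y$ on $P$. Since $B$ is integral over $R$, we can extend $y$ to a map $B\rightarrow\zpbar$. The algebra $R[1/p\Delta]$ is finite \'etale over $P[1/p\Delta]$, so \eqref{eq.expansion} gives, for all $r\in R$, the following identity in $\mbb{C}_p$:
\[ r(y)=\sum_\nu b_\nu(y)\sum_{s=1}^k\rho_\nu(1)(y_s)\,r(y_s). \]
If $\|\sigma(y)\|=0$, then every $\rho_\nu(1)$ vanishes at $y_1$ by \eqref{eq.dominate}. The identity would then express $y_1$ as a linear combination of $y_2,\ldots,y_k$, contradicting the linear independence of characters.

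\emph{Step 3: the estimate.} For elements of $\zpbar$, the inequality $|u^q-w^q|\leq|p|$ implies $|u-w|\leq|p|^{1/q}$. Fix $f\in\mc{F}$ with $|f(y)|=1$ and write $u=u_{f,\alpha}\in R[1/pf]$. Let $R'\subseteq B$ be the normalization of $R[w_\alpha]$. The element $(w_\alpha-u)/p^{1/q}$ of $R'[1/pf]$ has absolute value at most $1$ at every $\zpbar$-point of $R'[1/f]$. It therefore has no pole along any component of the special fiber, and by normality it lies in $R'[1/f]\subseteq B[1/f]$. Applying the $R$-linear map $\theta_a$ gives
\[ \sigma_{a,\alpha}-u\,\sigma_a\in p^{1/q}\,\Delta\tau[1/f]. \]
By \eqref{eq.dominate}, the value of the left side at $y$ has absolute value at most $|p|^{1/q}\|\sigma(y)\|$. Since $|u(y)-w|\leq|p|^{1/q}$, the left side of \eqref{eq.sections} obeys the same bound, and Step 2 makes the inequality strict.
\end{proof}

\subsection{The estimate on affine opens}
In this subsection we assume that $X$ is affine and that $\Delta$ has no zero on $X$. We identify $\qpbar$ with $\mbb{C}$ as a field in order to use topology. The first step is the bound on the generic fiber.

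\begin{lemma}\label{lemma.cells}
There is a constant $c$, depending only on $X\rightarrow\PP^D$ and $e$, with the following property. Let $n$ be arbitrary, let $Y\rightarrow X$ be a connected finite \'etale cover with a lift $Y\rightarrow S'$ to a component of $S_n$, and let $\LL$ be a $\Lambda$-local system on $Y$. If $Z\subseteq Y$ is the zero locus of $m$ sections $s_i\in H^0(S',\mc{O}(e_i))$ with $1\leq e_i\leq e+1$, then
\[ h_c^{d-m}(Z,\LL)\leq c\,[Y:X]\rk\LL. \]
\end{lemma}
\begin{proof}
We may assume $m\leq d$, so there are finitely many possibilities for $(e_1,\ldots,e_m)$. For general forms $F_i$ of degree $e_i$ on $\PP^D$, the zero locus $X_F\subseteq X$ is smooth of dimension $d-m$ and has the homotopy type of a fixed finite CW complex. Let $c$ bound the number of its cells. The preimage $Y_F\subseteq Y$ is a covering space of $X_F$, so Poincar\'e duality and the cellular chain complex give $h_c^{d-m}(Y_F,\LL)\leq c\,[Y:X]\rk\LL$.

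Let $W=\prod_iH^0(S',\mc{O}(e_i))$. By Lemma~\ref{lemma.semicontinuity} for $\LL[d]$, it suffices to treat a general point of $W$. Choose a smooth projective compactification $\overline{Y}$ with strict normal crossings boundary to which $Y\rightarrow S'$ extends. The tuples whose zero scheme is transverse to every stratum of $\overline{Y}$ form a Zariski open subset $W^\circ\subseteq W$. Over $W^\circ$, the zero loci in $Y$ form a topologically locally trivial family, so $h_c^{d-m}$ is constant. The forms on $\PP^D$ have no base points on $\overline{Y}$, so $W^\circ$ contains a general tuple $(F_i)$ by Bertini's theorem. The constant value is therefore $h_c^{d-m}(Y_F,\LL)$.
\end{proof}

\begin{proposition}\label{prop.estimate}
Let $q$ and $n$ be as in Lemma~\ref{lemma.local-roots}-(3). For $Y$ and $\LL$ as in Lemma~\ref{lemma.cells}, and for every $j\geq1$,
\[ h^{d-j}(Y,\LL)\leq4d^2c\,q^{-j}\,[Y:X]\rk\LL. \]
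\end{proposition}
\begin{proof}
Take the sections of Proposition~\ref{prop.sections}. Let $\mf{T}=\PP^D\times\PP^M\times\PP^{M'}$ over $\zpbar$, where the coordinates of the last factor are indexed by the pairs $(a,\alpha)$. By \eqref{eq.sections}, we have a morphism
\[ g=([z_i],[\sigma_a],[\sigma_{a,\alpha}]):Y\rightarrow\mf{T}_\eta. \]
Again by \eqref{eq.sections}, the reduction of each $\qpbar$-point of $g(Y)$ lies in the image of the closed immersion
\[ \iota:T=\PP^D_{\fpbar}\times\PP^M_{\fpbar}\rightarrow\mf{T}_s,\qquad([x_i],[v_a])\mapsto([x_i^q],[v_a],[x^\alpha v_a]). \]
Let $\mf{Y}$ be the reduced closure of $g(Y)$ in $\mf{T}$. It is flat over $\zpbar$, so $\mf{Y}_s$ has dimension $d$ and each of its closed points is the reduction of a point of $\mf{Y}(\qpbar)$. The points of $g(Y)$ are $p$-adically dense in $\mf{Y}(\qpbar)$, and reduction is locally constant. Thus $\mf{Y}_s\subseteq\iota(T)$ as sets.

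Put $\G=Rg_!\LL^\vee[d]$. The maps $g$ and $\pr_1\circ g$ are affine and quasi-finite, so $\G$ and $R\pr_{1*}\G$ are perverse, and so are their nearby cycles. Hence $\Psi\G=\iota_*\Q$ for a perverse sheaf $\Q$ on $T$ with support of dimension at most $d$. Since $[x_i]\mapsto[x_i^q]$ is a universal homeomorphism of $\PP^D_{\fpbar}$, the complex $R\pr_{1*}\Q$ is also perverse.

General hyperplanes in the three factors of $\mf{T}_s$ pull back under $\iota$, as sets, to general hypersurfaces of bidegrees $(1,0)$, $(0,1)$, and $(q,1)$. On the other hand, hyperplanes in the three factors of $\mf{T}_\eta$ pull back under $g$ to the zero loci of sections of $\mc{O}(1)$, $\mc{O}(e)$, and $\mc{O}(e+1)$ on $S'$. So, for $Z\subseteq T$ as in Proposition~\ref{prop.amplify}, Lemmas~\ref{lemma.specialize} and~\ref{lemma.cells} give
\[ h^{-m}(Z,\Q)\leq h^{-m}(Z_\eta,\G)=h_c^{d-m}(g^{-1}(Z_\eta),\LL^\vee)\leq c\,[Y:X]\rk\LL. \]
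We can therefore apply Proposition~\ref{prop.amplify} with $\gamma=c\,[Y:X]\rk\LL$. This gives the result, because proper base change and Poincar\'e duality show that
\[ h^j(T,\Q)=h^j(\mf{T}_\eta,\G)=h_c^{d+j}(Y,\LL^\vee)=h^{d-j}(Y,\LL).\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem.main}]
We no longer assume $X$ is affine. Applying Lemma~\ref{lemma.local-roots} at the image of each point, we obtain a finite cover of $X$ by non-empty affine opens $X_k$, each with its own data $(z,\Delta,\mc{F})$, such that $\Delta$ has no zero on $X_k$. Proposition~\ref{prop.estimate} applies to every intersection $X_I=\bigcap_{k\in I}X_k$, and the preimage $Y_I$ of $X_I$ in $Y$ is connected of degree $[Y:X]$. The Mayer--Vietoris spectral sequence gives
\[ h^i(Y,\LL)\leq\sum_{I\neq\emptyset}h^{i+1-\#I}(Y_I,\LL). \]
If $i<d$, all degrees on the right are less than $d$. Hence, for each $q$ and for $n$ large in terms of $q$, we have $h^i(Y,\LL)\leq c'q^{-1}[Y:X]\rk\LL$, with $c'$ independent of $q$, $Y$, $\Lambda$, and $\LL$. Taking $q\geq c'/\epsilon$ proves \eqref{eq.main}. When $X$ is projective, the case $i>d$ follows by Poincar\'e duality.
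\end{proof}

\section{The Siegel case}\label{s.siegel}
In this section we deduce the corollaries stated in the introduction.

\subsection{Setup}
Let $A/X$ be as in \ref{sss.abelian}. Fix a prime $p$, an isomorphism $\mbb{C}\cong\qpbar$, and an integer $N\geq3$ prime to $p$. Let $S_n^\circ$ be the connected Siegel variety of genus $\dim(A/X)$ and principal level $Np^n$, and let $S_n$ be its minimal compactification. Scholze proves in \cite[Theorems 3.3.18 and 4.1.1]{ScholzeTorsion} that the infinite level minimal compactification is covered by finitely many affinoid perfectoid opens. Each is the preimage of an affinoid at finite level, and its ring of integral elements is the completed colimit of those at finite level. The tower $(S_n^\circ)$ is thus perfectoid in the sense of \ref{sss.perfectoid}.

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor.level}]
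Let $X'\rightarrow X$ be a connected finite Galois cover, with group $G$, on which $A[N]$ is constant. A level structure gives a quasi-finite map $X'\rightarrow S_0^\circ$. Suppose $Y$ has level $p^n$, and let $Y'$ be a component of $Y\times_XX'$. Then $Y'\rightarrow S_0^\circ$ lifts to $S_n^\circ$, we have $[Y':X']\leq[Y:X]$, and $Y'\rightarrow Y$ is Galois with group contained in $G$. By the Hochschild--Serre spectral sequence and the bar resolution,
\[ h^i(Y,\LL)\leq\sum_{a=0}^i(\#G)^a\,h^{i-a}(Y',\LL). \]
We conclude by applying Theorem~\ref{theorem.main} to $X'$ with a smaller $\epsilon$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.singer}]
Betti numbers depend only on the characteristic of the field, and the rational ones are at most those modulo any prime. For $i\neq d$, (1) therefore follows from Corollary~\ref{cor.level} and Poincar\'e duality. For $i=d$ it then follows from $\chi(Y_m)=[Y_m:X]\,\chi(X)$.

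If the sequence is deep at two primes, the limit in (1) is uniform over all fields. The minimal number of generators of $H_i(Y_m,\mbb{Z})$ lies between $\dim H_i(Y_m,\mbb{Q})$ and $\max_\ell\dim H_i(Y_m,\mbb{F}_\ell)$. That of its torsion subgroup is at most the difference of these two numbers. This proves the assertions of (2) about homology.

Finally, by a theorem of Gasch\"utz \cite{Gaschuetz}, a finite solvable group $Q$ can be generated by
\[ 1+\max_M\left\lceil\dim H^1(Q,M)/\dim M\right\rceil \]
elements, where $M$ runs over the irreducible representations of $Q$ over finite prime fields. If $Q$ is a quotient of $\pi_1(Y_m)$, then $H^1(Q,M)$ injects into $H^1(Y_m,M)$. For $d\geq2$, Corollary~\ref{cor.level} shows that the displayed number is $o([Y_m:X])$, uniformly in $Q$. The same bound then holds for topological generators of the inverse limit of these quotients.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.mcg}]
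Let $X$ be the quotient of Teichm\"uller space by the level $p^2$ subgroup of $\Mod_g$. It is a smooth aspherical quasi-projective variety of dimension $3g-3$. By the Torelli theorem, the classifying map of its universal Jacobian has finite fibers. For $n\geq2$, a subgroup $\Gamma$ as in the statement corresponds to a cover $Y$ of level $p^n$, with $H^i(\Gamma,M)=H^i(Y,M)$ and $[Y:X]\leq[\Mod_g:\Gamma]$. The result follows from Corollary~\ref{cor.level}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABFG} M.~Ab\'ert, N.~Bergeron, M.~Fr\k{a}czyk, and D.~Gaboriau. On homology torsion growth. \emph{J. Eur. Math. Soc.} 27, 2025.

\bibitem{AOS} G.~Avramidi, B.~Okun, and K.~Schreve. Mod $p$ and torsion homology growth in nonpositive curvature. \emph{Invent. Math.} 226, 2021.

\bibitem{BBD} A.~Beilinson, J.~Bernstein, P.~Deligne, and O.~Gabber. Faisceaux pervers. \emph{Ast\'erisque} 100, second edition, 2018.

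\bibitem{BLLS} N.~Bergeron, P.~Linnell, W.~L\"uck, and R.~Sauer. On the growth of Betti numbers in $p$-adic analytic towers. \emph{Groups Geom. Dyn.} 8, 2014.

\bibitem{BV} N.~Bergeron and A.~Venkatesh. The asymptotic growth of torsion homology for arithmetic groups. \emph{J. Inst. Math. Jussieu} 12, 2013.

\bibitem{BhattCM} B.~Bhatt. Cohen--Macaulayness of absolute integral closures. arXiv:2008.08070.

\bibitem{BhattTowers} B.~Bhatt. Vanishing of cohomology in infinitely ramified towers. arXiv:2605.27188.

\bibitem{BL} S.~Bosch and W.~L\"utkebohmert. Formal and rigid geometry I. Rigid spaces. \emph{Math. Ann.} 295, 1993.

\bibitem{CE} F.~Calegari and M.~Emerton. Completed cohomology---a survey. In \emph{Non-abelian fundamental groups and Iwasawa theory}, Cambridge Univ. Press, 2012.

\bibitem{CS} A.~Caraiani and P.~Scholze. On the generic part of the cohomology of compact unitary Shimura varieties. \emph{Ann. of Math.} 186, 2017.

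\bibitem{DeligneFinitude} P.~Deligne. Th\'eor\`emes de finitude en cohomologie $\ell$-adique. In \emph{Cohomologie \'etale (SGA $4\frac12$)}, Lecture Notes in Math. 569, 1977.

\bibitem{DeligneCentral} P.~Deligne. Extensions centrales non r\'esiduellement finies de groupes arithm\'etiques. \emph{C. R. Acad. Sci. Paris} 287, 1978.

\bibitem{Fraczyk} M.~Fr\k{a}czyk. Growth of mod-2 homology in higher rank locally symmetric spaces. \emph{Duke Math. J.} 171, 2022.

\bibitem{FMW} M.~Fr\k{a}czyk, S.~Mellick, and A.~Wilkens. Poisson--Voronoi tessellations and fixed price in higher rank. arXiv:2307.01194.

\bibitem{Gaschuetz} W.~Gasch\"utz. Die Eulersche Funktion endlicher aufl\"osbarer Gruppen. \emph{Illinois J. Math.} 3, 1959.

\bibitem{Gromov} M.~Gromov. K\"ahler hyperbolicity and $L_2$-Hodge theory. \emph{J. Differential Geom.} 33, 1991.

\bibitem{HLS} C.~Hacon, A.~Lamarche, and K.~Schwede. Global generation of test ideals in mixed characteristic and applications. \emph{Algebr. Geom.} 11, 2024.

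\bibitem{HS} D.~Hansen and P.~Scholze. Relative perversity. \emph{Comm. Amer. Math. Soc.} 3, 2023.

\bibitem{Howe} S.~Howe. A cohomological smoothness conjecture for moduli of mixed characteristic local shtukas with one leg. Preprint, 2025.

\bibitem{IW} A.~Ivanov and J.~Weinstein. The smooth locus in infinite-level Rapoport--Zink spaces. \emph{Compos. Math.} 156, 2020.

\bibitem{Katz93} N.~Katz. Affine cohomological transforms, perversity, and monodromy. \emph{J. Amer. Math. Soc.} 6, 1993.

\bibitem{Katz03} N.~Katz. A semicontinuity result for monodromy under degeneration. \emph{Forum Math.} 15, 2003.

\bibitem{Lueck94} W.~L\"uck. Approximating $L^2$-invariants by their finite-dimensional analogues. \emph{Geom. Funct. Anal.} 4, 1994.

\bibitem{Lueck13} W.~L\"uck. Approximating $L^2$-invariants and homology growth. \emph{Geom. Funct. Anal.} 23, 2013.

\bibitem{Reinecke} E.~Reinecke. The cohomology of the moduli space of curves at infinite level. Preprint, 2019.

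\bibitem{Sawin} W.~Sawin, A.~Forey, J.~Fres\'an, and E.~Kowalski. Quantitative sheaf theory. \emph{J. Amer. Math. Soc.} 36, 2023.

\bibitem{ScholzePerfectoid} P.~Scholze. Perfectoid spaces. \emph{Publ. Math. IH\'ES} 116, 2012.

\bibitem{ScholzeTorsion} P.~Scholze. On torsion in the cohomology of locally symmetric varieties. \emph{Ann. of Math.} 182, 2015.

\end{thebibliography}

\end{document}
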